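# Finite-size exponents of eigenfunction moments in the localized phase on random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how the eigenfunction moments $P_q$ approach the thermodynamic limit in the localized phase of the Anderson model on small-world and random regular graphs. Let $q^*<1/2$ be the smaller root of the Abou-Chacra–Anderson–Thouless eigenvalue equation. Throughout the phase, we prove that the finite-size correction for $q>q^*$ is at most $N^{-\omega_q+o(1)}$, with $\omega_q=\min\{q,1/2,2q^*\}/q^*-1$. The same bound, with $q=1$, holds for the Shannon entropy. The exponent is optimal in the range $q^*<q<\min\{1/2,2q^*\}$. For $q\le q^*$ we prove the strong-multifractal law $P_q=N^{1-q/q^*+o(1)}$. For the inverse participation ratio, our bound decays strictly faster than the recently proposed correction $N^{-(1-2q^*)}$, which therefore cannot be the asymptotic law.

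## I. Introduction

Anderson localization on random graphs combines a solvable thermodynamic limit [1] with strong finite-size effects [2]. Two descriptions of these effects are in use.

The first is finite-size scaling of the eigenfunction moments $P_q$ [3]. It indicates that the localized phase is strongly multifractal: moments below an order $q^*(W)$, which depends on the disorder $W$, grow as a power of the volume $N$. Related predictions appear in Ref. [4]. References [5,6] connect $q^*$ to the cavity equations, and Ref. [6] identifies $N^{-1/q^*}$ as the scale of the smallest intensities.

The second is the renormalization-group flow of a running fractal dimension [7]. There the localized phase is a line of fixed points, labeled by the exponent $\omega$ of the finite-size correction. García-Mata *et al.* [8] connected the two descriptions on small-world graphs. They extended the flows to other moments, fitted $\omega$, and related it to the inverse localization length.

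Rizzo, Tarzia and Vecchiarelli [9] then proposed an explicit value. They derived a correction $\eta^{1-2q^*}$ on the infinite tree with level broadening $\eta$. With numerical support for the identification $\eta\sim1/N$, they concluded that $\omega=1-2q^*$ throughout the localized phase. Reference [10] uses the same identification. Rigorous work has established phase diagrams on trees [11–13] and on regular graphs of large degree [14], but to our knowledge gives none of these exponents.

Here we work directly on the finite graph, at real energy. We prove strong multifractality and bound the correction to every convergent moment. For $q\ge1/2$ the bound gives

$$\omega\ \ge\ \min\Big\{1,\ \frac{1-2q^*}{2q^*}\Big\}\ >\ 1-2q^* .$$

Finite volume and finite broadening are thus not interchangeable through $\eta\sim1/N$. We prove optimality of our exponent for the smaller convergent moments, but not for $q\ge1/2$.

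The derivation combines fractional moments [11], size-biasing along a path as used for branching processes [15], and a Lindeberg-type replacement of graph branches by tree branches.

## II. Random graph models

We consider

$$H=\sum_xV_x|x\rangle\langle x|+\sum_{\langle x,y\rangle}\big(|x\rangle\langle y|+|y\rangle\langle x|\big)\tag{1}$$

at a fixed real energy $E$. The site energies $V_x$ are independent, with a density $\rho$ that has bounded variation, decays at least exponentially, and is bounded below near $E$. This covers Gaussian disorder [8] and box disorder at the band center [9].

We treat two ensembles.

- The random regular graph (RRG) is uniform among simple graphs of degree $d\ge3$.
- The small-world graph (SWRG) is a ring of even length $N$ with a uniform random perfect matching. Each matched pair becomes a bond independently with probability $2p\in(0,1)$. The number of links fluctuates around $pN$, whereas it is fixed in Ref. [8].

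The *skeleton* is the RRG itself, or the ring with the whole matching. *Disorder* means the site energies and the bond variables. Sums over neighbors include only bonds that are present.

We reveal the skeleton edge by edge from a uniform site $o$. An edge that ends at a site already seen is a *collision*. If $m\le\sqrt N$ sites have been seen, then

$$\mathbb P(\text{the next edge is a collision}\mid\text{history})\le Cm/N .\tag{2}$$

For the SWRG, regard the ring as a uniform random cycle. For the RRG this is the usual switching estimate [16]: a given unrevealed edge can be switched with order $N$ others, and each resulting graph arises at most $d^2$ times. We use no other property of the skeleton's distribution.

Without collisions the skeleton is an infinite tree. On it, with $c$ running over children, the cavity recursion reads

$$\Gamma_v=\Big(V_v-E-\sum_c\Gamma_c\Big)^{-1},\qquad g_v=\Gamma_v\Big(\delta_v-\sum_cg_c\Big).\tag{3}$$

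At the root we set

$$\Sigma=\sum_c\Gamma_c,\qquad\varphi=\delta_o-\sum_cg_c .\tag{4}$$

We fix a real stationary law for $\Gamma$, one for each edge type. Then $\varphi(x)$ is the product of the factors $-\Gamma_v$ along the path to $x$. Appendix A shows that, for $0<t<1$ and large $n$,

$$\mathbb E_\infty\sum_{|x|=n}|\varphi(x)|^t\ \asymp\ \mathbb E_\infty\,\rho(E+\Sigma)\sum_{|x|=n}|\varphi(x)|^t\ \asymp\ \lambda(t)^n ,\tag{5}$$

where $\asymp$ denotes equality up to constant factors. Here $\lambda$ is the leading eigenvalue of the operator of Ref. [1]. It is analytic, log-convex and nonincreasing, and $\lambda(0)>1$.

The *localized phase* is defined by the usual stability criterion [1,12]: $\lambda(t)<1$ for some $t<1$. We assume this throughout. There is then a unique $s^*\in(0,1)$ with

$$\lambda(s^*)=1,\qquad q^*\equiv s^*/2 ,\tag{6}$$

and $\lambda'(s^*)<0$. The tail exponent called $\beta$ in Ref. [9] is the other root, $1-q^*$.

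## III. Scaling of eigenfunction moments

Let $G^A$ be the resolvent $(H-E)^{-1}$ with the sites of $A$ deleted, extended by zero on $A$. On the finite graph put $\Sigma=\sum_{i,j\sim o}G^o(i,j)$ and $\varphi=\delta_o-\sum_{i\sim o}G^o(i,\cdot)$.

The energy $E$ is an eigenvalue when $V_o=E+\Sigma$, and its eigenvector is then $\psi=\varphi/\|\varphi\|_2$. Since $\partial E_n/\partial V_o=\psi_n(o)^2$, integration over $V_o$ gives

$$\langle\Phi\rangle_N\equiv\frac{\mathbb E\sum_n\delta(E-E_n)\Phi(\psi_n)}{\mathbb E\sum_n\delta(E-E_n)}=\frac{\mathbb E_N[\rho(E+\Sigma)\Phi(\psi)]}{\mathbb E_N[\rho(E+\Sigma)]}.\tag{7}$$

The last expression also defines $\langle\Phi\rangle_\infty$ on the tree. We study $P_q=\langle\sum_x|\psi_x|^{2q}\rangle$ and $S_1=-\langle\sum_x\psi_x^2\ln\psi_x^2\rangle$. We write $X\prec Y$ if $X\le C_\epsilon N^\epsilon Y$ for every $\epsilon>0$.

We prove three results, for both ensembles and everywhere in the localized phase.

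**(i) Rate of convergence.** For $q>q^*$,

$$|P_q(N)-P_q(\infty)|\prec N^{-\omega_q},\qquad|S_1(N)-S_1(\infty)|\prec N^{-\omega_1},\tag{8}$$

where

$$\omega_q=\frac{\min\{q,\ 1/2,\ 2q^*\}}{q^*}-1 .\tag{9}$$

**(ii) Strong multifractality.** For $0<q\le q^*$,

$$P_q(N)=N^{1-q/q^*+o(1)} .\tag{10}$$

**(iii) Optimality.** For every closed interval $I\subset(q^*,\min\{1/2,2q^*\})$ of positive length,

$$\max_{q\in I}\ N^{\omega_q}\,|P_q(N)-P_q(\infty)|=N^{o(1)} .\tag{11}$$

They rest on one comparison. Fix $a$ with $s^*<a<\min\{1,2s^*\}$. Let $\phi$ be invariant under relabeling of sites, with $|\phi|\le1$ and $|\phi(\chi)-\phi(\chi')|\le\sum_x|\chi_x-\chi'_x|^a$. Then, uniformly in $\phi$,

$$\big|\mathbb E_N[\rho(E+\Sigma)\phi(\varphi)]-\mathbb E_\infty[\rho(E+\Sigma)\phi(\varphi)]\big|\prec N^{1-a/s^*}.\tag{12}$$

Section IV proves Eq. (12), and Sec. V deduces (i)–(iii).

## IV. Comparison with the infinite tree

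Fix $s\in(s^*,a)$ and put $b=a-s$. Then $b<s$, $b<1-s$ and $2b<1$. For vectors we write $\|\chi\|=(\sum_x|\chi_x|^s)^{1/s}$. Thus $\|\cdot\|^s$ is subadditive, and $|\phi(\chi)-\phi(\chi')|\le\|\chi-\chi'\|^a$. It suffices to prove Eq. (12) with right side $N^{-b/s}$, since $s$ can be taken arbitrarily close to $s^*$.

### A. Path expansion

We use two bounds of the type introduced in Ref. [11]. They are proved in Appendix B for exponents in $(0,1)$. First, averaging only over the energies in $I\cup J$,

$$\mathbb E|\det G[I,J]|^t\le C^{|I|}.\tag{13}$$

Second, let $\mathbb E_{xy}$ average over $V_x,V_y$, and let $w$ be a ratio of polynomials that are affine in each of them. Then

$$(\mathbb E_{xy}|w|^t)^{1/t}\asymp(\mathbb E_{xy}|w|^{t'})^{1/t'}.\tag{14}$$

By Hölder's inequality, any resolvent $G'$ containing the sites $x,y$ therefore satisfies

$$\mathbb E_{xy}|w|^t|G'(x,y)|^{t'}\le C\,\mathbb E_{xy}|w|^t\qquad(t+t'<1).\tag{15}$$

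Iterating the Schur formula gives the expansion in self-avoiding paths starting at $j$:

$$G^A(j,\cdot)=\sum_{|\gamma|\le\ell}w_\gamma\,\delta_{{\rm end}(\gamma)}-\sum_{|\gamma|=\ell}w_\gamma\sum_{i\sim{\rm end}(\gamma)}G^{A\cup\gamma}(i,\cdot).\tag{16}$$

Here $|\gamma|$ counts sites. The weight is $w_\gamma=\pm\det G^A[\gamma,\gamma]$ if all bonds of $\gamma$ are present, and zero otherwise.

Mark $k$ of the $n$ sites of $\gamma$, including both ends. Suppose that the side branches of the unmarked sites, down to depth $R+1$, are disjoint trees avoiding $\gamma$ and $A$. Together with $\gamma$ they form the *tube* $T$. Appendix B proves that, for $s^*<t<1$,

$$\mathbb E_T|w_\gamma|^t\le\Xi_\gamma,\qquad\sum_\gamma\Xi_\gamma\le C^k\lambda(t)^n\big[1+Cn^C\lambda(t)^R\big]^n .\tag{17}$$

The average is over the disorder in the tube, and *everything outside it is arbitrary*. The number $\Xi_\gamma$ depends only on the marks and on the itinerary of $\gamma$, meaning the corresponding path in the tree. The sum runs over itineraries with fixed marks.

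Call $A$ *explored* if the revealed edges are those touching $A$ and $|A|\le e^{C\sqrt{\ln N}}$. Let $\partial A$ be its set of outer neighbors. The estimates below are conditional on the exploration and uniform in it. Take $\ell=\lceil\ln^2N\rceil$ and $R=\lceil\sqrt{\ln N}\rceil$.

To *plant* an itinerary at $j\in\partial A$, we reveal the path and discard it if it meets itself or $A$. We then reveal the side branches of each site in turn, abandoning them at their first collision. We mark the two ends, and every site that holds an endpoint of a collision on itself or in its side branches.

Each collision adds at most two marks. By Eq. (2), $m$ collisions have probability at most $(N^{-1+o(1)})^m$, and their marks can be placed in at most $\ell^{2m}$ ways. Equation (17) then gives

$$\mathbb E\sum_{|\gamma|=n}\Xi_\gamma\prec\lambda(t)^n,\qquad\mathbb E\sum_{|\gamma|=n}\Xi_\gamma\mathbf 1_{\rm collision}\prec\lambda(t)^n/N\qquad(n\le\ell).\tag{18}$$

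Finally we add the abandoned pieces to $T$ and reveal all edges touching $T$, so that $A\cup T$ is explored.

The last sum in Eq. (16) is negligible. Each product $w_\gamma G^{A\cup\gamma}(i,x)$ is a cofactor divided by a determinant. By Eq. (14) with $t'=t/2$, Cauchy–Schwarz and Eq. (13), its $t$-th moment is at most $C\mathbb E|w_\gamma|^t$. The moments of order $t<1$ of the remainder are thus smaller than any power of $N$. Hölder's inequality lets us drop it in every use below.

Any vector obeying $(H-E)\chi=0$ outside $U$ can be written as

$$\chi=\sum_{x\in U}\chi(x)\,\varphi^U_x,\qquad\varphi^U_x=\delta_x-\sum_{i\sim x}G^U(i,\cdot).\tag{19}$$

The vectors $\varphi_x^U$ do not depend on the disorder inside $U$. Define

$$\sigma_A=\max_{i\ne j\in\partial A}|G^A(i,j)|,\qquad Q_A=1+\max_{i\in\partial A}\|G^A(i,\cdot)\| .$$

Then

$$\mathbb EQ_A^s\prec1,\qquad\mathbb E\,\sigma_A^sQ_A^b\prec N^{-1},\qquad\mathbb E(\sigma_AQ_A)^b\prec N^{-b/s}.\tag{20}$$

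The first bound follows from Eqs. (16) and (18). For the second, plant the paths from $i$ to $j$, each of which needs a collision. Expand $G^A(k,\cdot)$ by Eq. (19) with $U=A\cup T\cup\{k\}$. Equation (15) removes the coefficients $G^A(k,x)$, and the first bound controls $\varphi_x^U$. Equation (18) then supplies the factor $1/N$. The third bound is Hölder's inequality for the measure $Q_A^b\,d\mathbb P$.

Normalized eigenvectors obey a stronger bound. Let $\mathcal K(A)\le N^{1/s}$ be the largest ratio $\|\chi\|/\|\chi\|_2$ among solutions of $(H-E)\chi=0$ outside $A$. By Eq. (19),

$$\mathcal K(A)^s\le|A|+C\sum_{j\in\partial A}\|G^A(j,\cdot)\|^s .$$

Also $\mathcal K(A)\le\mathcal K(A\cup T)$, and the latter does not depend on the disorder in the tube. Planting therefore bounds $\mathbb E\mathcal K(A)^{(m+1)s}$ by $N^{o(1)}\sup_T\mathbb E\mathcal K(A\cup T)^{ms}$. Since $\|\psi\|\le\mathcal K(\{o\})$, induction gives

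$$\mathbb E_N\|\psi\|^m\prec1\qquad\text{for every fixed }m.\tag{21}$$

### B. Decoupling of cavities

Deleting one boundary site has little effect on another, even when resonant configurations are given extra weight. Let $j,k,v\in\partial A$ with $k\ne v$, and put $\Delta=G^A(k,\cdot)-G^{A\cup v}(k,\cdot)$. For $\hat G=G^A$ or $\hat G=G^{A\cup v}$, we claim

$$\mathbb E\big[(1+\|\hat G(j,\cdot)\|^s)\min(1,\|\Delta\|)^b\big]\prec N^{-b/s}.\tag{22}$$

Plant the paths from $j$, taking $T$ empty for the term $1$. Explore $U=A\cup T\cup\{k,v\}$. Collisions contribute $\prec1/N$ in total. Without collisions, $U\setminus A$ has two or three connected clusters, and $k$ and $v$ lie in different ones.

On $U\setminus A$ we have $G^A=(X-\Theta)^{-1}$. The matrix $X$ is block diagonal over the clusters. The matrix $\Theta$ couples only different clusters, and its operator norm is $\prec\sigma_U$. Let

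$$P=\prod_\alpha\big(1+\|X_\alpha^{-1}\|_{\rm op}+\|X_{\alpha\setminus v}^{-1}\|_{\rm op}\big).$$

Since $\Theta$ has no diagonal blocks, $\|X^{-1}\Theta X^{-1}\|_{\rm op}\le C\|\Theta\|_{\rm op}P$. If $\|\Theta\|_{\rm op}P\le1/2$, the Neumann series gives the same bound for $(X-\Theta)^{-1}-X^{-1}$. This also holds with $v$ deleted, and that deletion leaves row $k$ of $X^{-1}$ unchanged. By Eq. (19),

$$\min(1,\|\Delta\|)\prec\sigma_UQ_UP ,$$

which is trivially true when $\|\Theta\|_{\rm op}P>1/2$.

Each cluster enters $P$ only once. Average first over the tube, using Eqs. (15) and (17), and then over the other clusters. This bounds the conditional mean of $|w_\gamma|^sP^b$ by $N^{o(1)}\Xi_\gamma$. Equations (20) and (18) now give Eq. (22).

### C. Decay of influence along the tree

Cut the tree into blocks of $L+1$ generations, with $L$ a large constant. For a block root $r$ at level $n$, let $B_0,\dots,B_{n-1}$ be the blocks above it, with roots $r_0=o,\dots,r_{n-1}$. Call their union $A_r$ and put $r_n=r$.

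Let $B_n$ be empty or a connected part of the next block containing $r$. For $n=0$ we require it to contain $o$ and its skeleton neighbors. Put $A=A_r\cup B_n$.

Assign arbitrary data $z_i=(\Gamma_i,g_i)$ to the sites of $\partial A$ and run Eqs. (3) and (4). Let $f_A(z)$ be the average of $\rho(E+\Sigma)\phi(\varphi)$ over the energies in $A$ and the bonds touching $A$. Let $h(z)$ be $f_A(z)$ minus its value with the branch at $r$ deleted, and let $h=f_A$ for $n=0$.

Write $\Omega(z)=1+\sum_i\|g_i\|^s$ and $|z-z'|=\max_i(|\Gamma_i-\Gamma_i'|+\|g_i-g_i'\|)$. We show that

$$\begin{aligned}|h(z)|&\le c_r\,\Omega(z),\\|h(z)-h(z')|&\le c_r[\Omega(z)+\Omega(z')]\min(1,|z-z'|)^b,\\\sum_{r\text{ at level }n}c_r&\le C(n+1)^3\,2^{-n}.\end{aligned}\tag{23}$$

*One block.* Equation (3) gives $g_{r_k}=\chi_k+\tau_kg_{r_{k+1}}$, with $\varphi$ on the left for $k=0$. The vector $\chi_k$ collects the sites of $B_k$ and its other boundary vectors. Its coefficients are products of $\Gamma$'s. Integrating the energies from the top down gives $\mathbb E\|\chi_k\|^s\le C\Omega$.

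Let $u$ be the parent of $r_{k+1}$. Let $w$ be the weight of the path strictly between $r_k$ and $u$, with both deleted. Let $\mathcal G$ be the diagonal Green function at $u$ with $r_k$ deleted. Then $|\tau_k|\le|\Gamma_{r_k}w\,\mathcal G|$, without the first factor if $k=0$. Deleting $u$ changes $1/\Gamma_{r_k}$ by at most $w^2|\mathcal G|$.

Define $\theta_k=C\sup\max_{t=s,a}\mathbb E|w|^t$, where the supremum is over boundary data and $C$ does not depend on $L$. Integration over $V_{r_k}$ and $V_u$ gives $\mathbb E|\tau_k|^t\le\theta_k$ for $t=s,a$.

Since $\rho$ has bounded variation, deleting $u$ changes the law of $\Gamma_{r_k}$ in total variation by at most $C\mathbb E\min(1,w^2|\mathcal G|)\le C\mathbb E|w|^s$. After this deletion the law no longer depends on $\Gamma_{r_{k+1}}$. The Markov kernel from $\Gamma_{r_{k+1}}$ to $\Gamma_{r_k}$ therefore contracts measures of zero mass by $\theta_k$.

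Apply Eq. (17) with $R=\lceil\sqrt L\rceil$, marking the first site and the last $R+2$. The boundary data only shift energies outside the tube. For large $L$ we obtain

$$\sum_{r_{k+1}}\theta_k\le e^{C\sqrt L}\lambda(s)^L\le\tfrac12 .\tag{24}$$

*The chain.* Put $\chi_n=g_r$, $\pi_j=\tau_0\cdots\tau_{j-1}$ and $\varphi_j=\sum_{k\le j}\pi_k\chi_k$. Let

$$Y_j=\rho(E+\Sigma)[\phi(\varphi_j)-\phi(\varphi_{j-1})],$$

with no subtraction for $j=0$. For $j<n$, $Y_j$ depends on the deeper blocks only through $\Gamma_{r_{j+1}}$. Let $\Psi_j$ be its mean as a function of that variable. Then

$$h=\mathbb EY_n+\sum_{j<n}\int\Psi_j\,d(\mu_{j+1}-\mu^0_{j+1}),\tag{25}$$

where $\mu_{j+1}$ and $\mu^0_{j+1}$ are the laws of $\Gamma_{r_{j+1}}$ with and without the branch at $r$.

We have $|Y_0|\le C$ and $|Y_j|\le C\|\pi_j\chi_j\|^s$ for $j\ge1$. Averaging over $B_0,B_1,\dots$ in order gives $|\Psi_j|\le C\Omega\prod_{k<j}\theta_k$, and likewise for $\mathbb EY_n$. The signed measure in Eq. (25) has norm at most $2\prod_{j<k<n}\theta_k$. So each term contains every factor $\theta_k$ except possibly one.

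For the second line of Eq. (23), change one datum at a time. Suppose it is attached to $B_m$.

1. **Changing $\Gamma_i$ by $\delta$.** This shifts the energy of the parent of $i$. Uniformly in $\zeta$,
$$\int|\rho(y+\delta)-\rho(y)|\,(1+|y-\zeta|^{-s})\,dy\le C\min(1,|\delta|)^{1-s},\tag{26}$$
as one sees by splitting at $|y-\zeta|=|\delta|$. For $m\le j$, this bound replaces the factor from $B_m$ in $\Psi_j$ or $\mathbb EY_n$. For $m>j$, it bounds the change of one Markov kernel. That change has zero mass, so the remaining contractions still apply.

2. **Changing $g_i$ by $\delta$.** This adds $\kappa\delta$ to $\chi_m$, where $\kappa$ is a product of $\Gamma$'s in $B_m$. It affects only the $Y_j$ with $j\ge m$. The term $Y_m$ changes by at most $C|\pi_m\kappa|^s\|\delta\|^s$, and
$$\|\delta\|^s\le[\Omega(z)+\Omega(z')]\min(1,\|\delta\|)^b .$$
For $j>m$ the change is a second difference of $\phi$. It is at most
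$$C\min(1,\|\pi_j\chi_j\|,\|\pi_m\kappa\delta\|)^a\le C\|\pi_j\chi_j\|^s(1+|\pi_m\kappa|^b)\min(1,\|\delta\|)^b .$$
Each $\tau_k$ with $k\ne m$ appears with power $s$ or $a$, and no $\Gamma$ appears with a power above $a<1$. The same averages therefore apply.

In both cases at most one further factor $\theta_k$ is lost. There are at most $C(n+1)$ data, so we can take $c_r=C(n+1)\sum_{j,m\le n}\prod_{k<n,\ k\ne j,m}\theta_k$. Summing with Eq. (24) completes Eq. (23).

### D. Replacing the graph by the tree

A site $i\in\partial A$ can carry its *graph datum* $(G^A(i,i),G^A(i,\cdot))$. It can instead carry a *tree datum*, which is an independent stationary pair whose vector lives on new labels.

We first treat the root. Let $A$ consist of $o$ and its skeleton neighbors. Collisions have probability $O(1/N)$. Otherwise, run Eqs. (3) and (4) on the graph data, and call the outputs $\Gamma_i$, $\Sigma^0$ and $\varphi^0$. Put $P=1+\max_i|\Gamma_i|$.

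Except with conditional probability $C\min(1,\sigma_A)$, the product $\sigma_AP$ is small. The Neumann series then gives $|G^o(i,j)-\delta_{ij}\Gamma_i|\le C\sigma_A|\Gamma_i\Gamma_j|$. Hence

$$|\phi(\varphi)-\phi(\varphi^0)|\le C(\sigma_AQ_AP^2)^b,\qquad|\Sigma-\Sigma^0|\le C\sigma_A\max_{i\sim o}\Gamma_i^2 .$$

The conditional mean of $P^{2b}$ is bounded.

To handle jumps of $\rho$, fix a number $e$ and write $y=1/\Gamma_i$. The event $|\Sigma^0-e|\le C\sigma_A\Gamma_i^2$ reads $|y(1-e'y)|\le C\sigma_A$, with $e'$ independent of $V_i$. This quadratic has modulus at least half the distance to its nearest root, so the event has probability at most $C\sigma_A$. Integrating in $e$ against $|d\rho|$ and using Eq. (20), we find that $\mathbb E_N[\rho\phi]$ differs from $\mathbb Ef_A$ by $\prec N^{-b/s}$.

Now order the tree from left to right. For a block root $r\ne o$, put tree data on the sites of $\partial A_r$ to the left of $r$, and graph data on those to its right. Take $f_{A_r}$ with the graph datum at $r$, and subtract its value with a tree datum at $r$. Let $\mathcal E_r$ be the mean of this difference, counted as zero if exploring $A_r$ produces a collision.

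We may replace $f$ by $h$ in this difference, so $|\mathcal E_r|\prec c_r$. We claim that

$$\Big|\mathcal E_r-\sum_{r'}\mathcal E_{r'}\Big|\prec c_rN^{-b/s},\tag{27}$$

where $r'$ runs over the next block roots below $r$.

Add the sites $v$ of the block of $r$ to the explored set $A$ one at a time. Each addition causes three errors.

1. The graph data at sites $k\ne v$ change from $G^A$ to $G^{A\cup v}$. By Eqs. (23) and (22), this costs $\prec c_rN^{-b/s}$.
2. Revealing the edges at $v$ may produce a collision. By Eqs. (2), (20) and (23), this costs $\prec c_r/N$.
3. Without a collision, the graph datum at $v$ obeys Eq. (3) with $V_v$ shifted by $\sum_{c\ne c'}G^{A\cup v}(c,c')$. No other datum now depends on $V_v$ or on the bonds below $v$. We can therefore average over them and remove the shift, as in Eq. (26). Each $G^{A\cup v}(c,c')$ is an entry of a vector $\Delta$ in Eq. (22), so this also costs $\prec c_rN^{-b/s}$.

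The term with a tree datum at $r$ incurs only the first two errors. By stationarity and relabeling, it then equals the term with tree data at all the $r'$. Replacing the data at the $r'$ one by one, from left to right, gives Eq. (27).

The same steps in the first block give $\mathbb E_N[\rho\phi]-\mathbb E_\infty[\rho\phi]=\sum_{r\text{ at level }1}\mathcal E_r$, with error $\prec N^{-b/s}$. Iterate Eq. (27) down to level $\ell$. By Eq. (23), the errors sum to $\prec N^{-b/s}$, and the last level contributes $\prec2^{-\ell}$. This proves Eq. (12).

## V. Moments and beta-function flows

### A. Convergent moments and the information-dimension flow

Taking $\phi=1$ controls the denominator of Eq. (7). Its limit is positive because $\Sigma$ has full support (Appendix A).

Let $F(0)=0$ and $|F(x)-F(y)|\le|x-y|^a$ on $[0,1]$. Put $\Phi=\sum_xF(|\psi_x|)$ and $Y=\sum_x|\psi_x|^a$, so that $|\Phi|\le Y$. Extend the normalization to all vectors by $\psi=\varphi/\max(1,\|\varphi\|_2)$. Then

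$$\sum_x|\psi_x-\psi_x'|^a\le(1+Y)\sum_x|\varphi_x-\varphi'_x|^a .$$

Let $c_M$ equal one for $Y\le M$, vanish for $Y\ge2M$, and be linear in between. For $M\ge1$, both $c_M/3$ and $c_M\Phi/(9M)$ are admissible in Eq. (12).

Applying Eqs. (12) and (21) to $c_M$ gives

$$\langle\mathbf 1_{Y>2M}\rangle_\infty\prec M^{-m}+N^{1-a/s^*}.$$

Choosing $N$ to be a large power of $M$ shows that $Y$ has all moments on the tree. With $M=N^\epsilon$, the cutoff is then negligible on both the graph and the tree. Uniformly in $F$, we obtain

$$\Big|\Big\langle\sum_xF(|\psi_x|)\Big\rangle_N-\Big\langle\sum_xF(|\psi_x|)\Big\rangle_\infty\Big|\prec N^{1-a/s^*}.\tag{28}$$

Take $F$ proportional to $x^{2q}$ or to $-x^2\ln x^2$, and let $a$ increase to $\min\{2q,1,2s^*\}$. This proves (i).

The flows of Refs. [7,8] use $D_q=(1-q)^{-1}d\ln P_q/d\ln N$, $D_1=dS_1/d\ln N$ and $\beta_q=d\ln D_q/d\ln N$. Suppose a trajectory ends at $(D_q,\beta_q)=(0,-\omega)$. Integrating twice shows that the correction is $N^{-\omega+o(1)}$. Hence

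$$\omega\ge\omega_q>0 .\tag{29}$$

This excludes the alternative $\beta_1\to0^-$ discussed in Ref. [8]. It also excludes the endpoint $-(1-2q^*)$ for every $q\ge1/2$.

### B. Small moments

We first count amplitudes on the tree. For every $\epsilon>0$ and all small $u$,

$$\big\langle\#\{x:\ u^{1+\epsilon}\le|\psi_x|\le u^{1-\epsilon}\}\big\rangle_\infty\ge u^{-s^*+\epsilon}.\tag{30}$$

To see this, weight the disorder and the sites at distance $n$ by $\rho(E+\Sigma)|\varphi(x)|^{s^*}$. By Eq. (5), this measure has mass $\asymp1$. Chernoff's bound shows that $n^{-1}\ln|\varphi(x)|$ concentrates at $\lambda'(s^*)$ under it. Take $n=\lceil\ln u/\lambda'(s^*)\rceil$. The mean number of sites with $u^{1+\epsilon'}\le|\varphi(x)|\le u^{1-\epsilon'}$ is then at least $cu^{-s^*(1-\epsilon')}$.

The event $\|\varphi\|_2>u^{-\epsilon/2}$ contributes at most

$$u^{-s(1+\epsilon')+\epsilon\delta/2}\,\big\langle\|\psi\|^s\,\|\varphi\|_2^{s+\delta}\big\rangle,\qquad\delta=(a-s^*)/3 .$$

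For $s$ near $s^*$ this average is finite, since $\|\psi\|$ has all moments and $\langle\|\varphi\|_2^a\rangle<\infty$. The contribution is negligible once $\epsilon'$ and $s-s^*$ are small compared with $\epsilon\delta$. This proves Eq. (30).

Now let $q\le q^*$. The inequality $\sum_x|\psi_x|^{2q}\le N^{1-2q/s}\|\psi\|^{2q}$ and Eq. (21) give the upper bound in Eq. (10).

For the lower bound, take $F(x)=\min(u,x)^a$ with $u=N^{-1/s^*+\epsilon}$. Its tree average is at least $u^{a-s^*+o(1)}$, which exceeds the error in Eq. (28). Since $F(x)\le u^{a-2q}x^{2q}$, we get $P_q(N)\ge u^{2q-s^*+o(1)}$. Letting $\epsilon\to0$ proves (ii).

For (iii), consider

$$\mathcal D(z)=N^{z/s^*-1}\big[P_{z/2}(\infty)-P_{z/2}(N)\big],$$

which is analytic for $s^*<{\rm Re}\,z<\min\{1,2s^*\}$. The function $x^z$ is Hölder of exponent ${\rm Re}\,z$, with constant $|z|/{\rm Re}\,z$. So Eq. (28) gives $|\mathcal D(z)|\prec|z|$ uniformly on closed substrips. This includes the upper bound in Eq. (11).

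Suppose that $|\mathcal D|\le N^{-c}$ on the interval $2I$ along a subsequence, and fix $\alpha\in2I$. The two-constants theorem, applied to a rectangle slit along $2I$, gives $|\mathcal D(\alpha+iy)|\le N^{-\epsilon}$ for $|y|\le1$ and some $\epsilon>0$. Set $u=N^{-1/s^*-2\epsilon}$ and

$$F(x)=\Big(\frac xu\Big)^\alpha\exp\Big[-\frac{\ln^2(x/u)}{4\epsilon\ln N}\Big]=\int\Big(\frac xu\Big)^{\alpha+iy}k(y)\,dy ,$$

where $k\propto N^{-\epsilon y^2}$ is a probability density. We have three estimates for the average of $\sum_xF(|\psi_x|)$.

- On the tree it is at least $N^{1+2\epsilon s^*-o(1)}$, by Eq. (30).
- On the graph it is at most $N\max F=N^{1+\epsilon\alpha^2}$.
- The two differ by at most $N^{1+\epsilon(2\alpha-1)+o(1)}$, by the bounds on $\mathcal D$.

Both $\alpha^2$ and $2\alpha-1$ are smaller than $2s^*$, so these estimates are incompatible. This proves (iii).

## VI. Discussion and conclusion

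We have derived from the Hamiltonian the two localized regimes that Ref. [8] describes by fits, and we have bounded the finite-size correction for every $q>q^*$.

Equation (9) has a simple heuristic reading. Two typical states are coupled by an amplitude of order $u_N=N^{-1/(2q^*)}$, far below the level spacing. The smaller amplitudes missing from the graph change $P_q$ by $Nu_N^{2q}$. Resonances at coupling $u_N$ have probability $Nu_N$, as in the localized phase of Rosenzweig–Porter and Lévy matrices [17]. Short loops contribute $1/N$. The largest of these three terms is $N^{-\omega_q}$.

In terms of the exponent $\kappa=1-2q^*$ of Ref. [9], our bound for the inverse participation ratio reads

$$|P_2(N)-P_2(\infty)|\le N^{-\min\{1,\ \kappa/(1-\kappa)\}+o(1)} .$$

It applies to the model studied there and rules out an asymptotic correction $N^{-\kappa}$ with nonzero amplitude. It does not affect the finite-$\eta$ result. The two exponents agree to first order in $\kappa$, so the proposed near-critical flow [9,10] is not contradicted. With the usual law $\kappa\propto(W-W_c)^{1/2}$, Eq. (29) also confirms their conclusion that $\omega$ cannot vanish linearly at the transition, as was proposed in Ref. [8].

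Several questions remain open. We expect Eq. (9) to be sharp for $q\ge\min\{1/2,2q^*\}$, with the entropy at $q=1$, but we have proved only the upper bound on the correction there. We have not shown that the derivatives defining $\beta_q$ converge. Finally, our constants are not uniform near $W_c$, so the results do not describe the critical point or the sizes at which the asymptotic regime begins.

## Appendix A: The transfer operator

The density of $1/\Gamma$ is at most $\sup\rho$, so that of $\Gamma$ is at most $C/x^2$. If a sum of boundedly many independent terms is large, one of them is large. Hence $1/\Gamma$ has density at most $C/(1+x^2)$. Inversion preserves this bound. It therefore holds for $\Gamma$ and for every nonempty sum of independent $\Gamma$'s and site energies that we use.

For small $e$, the support of $\Gamma$ is invariant under $x\mapsto1/(e-mx)$. Here $m=d-1$ for the RRG, and $m=1$ for a ring branch. These maps are elliptic, and $e$ can be chosen to give an irrational rotation. The support is thus all of $\mathbb R$, and the same follows for matching branches.

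Take a path of $n$ sites, cut its two continuations, and replace its side branches by stationary $\Gamma$'s. This leaves a tridiagonal matrix $J$ with independent diagonal entries $y_j$. Let $Z_n(t)$ be the sum over itineraries of $\mathbb E|\det J|^{-t}$, counting zero when a path bond is absent.

The determinants obey $D_j=y_jD_{j-1}-D_{j-2}$. The associated operator acts on continuous even functions, homogeneous of degree $-t$, with one function per edge type:

$$(\mathcal L_tF)(v_1,v_0)=\sum\mathbb EF(yv_1-v_0,v_1)=\sum|v_1|^{-t}\int p_y(z+v_0/v_1)F(z,1)\,dz .$$

Here $p_y$ is the density of $y$. The sum runs over next steps, weighted by the probability that the bond is present. In the variable $v_0/v_1$, this is the adjoint of the operator of Ref. [1].

The density bound gives $\mathbb E|yv_1-v_0|^{-t}\asymp|\mathbf v|^{-t}$. Thus $\mathcal L_t$, viewed on the unit circle, is bounded and analytic for $|{\rm Re}\,t|<1$.

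By continuity of translations in $L^1$, it maps bounded sets to sets that are equicontinuous away from $v_1=0$. One step gives uniformly small weight to a small neighborhood of that direction, so $\mathcal L_t^2$ is compact. A fixed power is strictly positive, because $p_y>0$ whenever a side branch is present. The Krein–Rutman theorem and analytic perturbation theory give a simple leading eigenvalue $\lambda(t)$, analytic in $t$, and $Z_n(t)\asymp\lambda(t)^n$.

Read the path from $x$ toward $o$. Then $|\varphi(x)|=|D_n|^{-1}$, and the top cavity variable is $D_{n-1}/D_n$. Averaging $\rho(E+\Sigma)$ over the other branches gives a positive continuous function of this variable, bounded by $C/(1+x^2)$. Its product with $|D_n|^{-t}$ is an admissible nonnegative $F$. This proves Eq. (5).

Log-convexity of $\lambda$ follows from Hölder's inequality. Monotonicity follows from Eq. (15) with $w=G'(1,n)=J^{-1}(1,n)$. Finally, $\lambda(0)>1$ is the branching rate.

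## Appendix B: Path weights in an arbitrary environment

*Proof of Eq. (13).* We allow ${\rm Im}\,G\ge0$. A principal minor is a product of diagonal Green functions with sites deleted in turn. Integrating the energies in the same order costs a constant per site.

For a general minor, put $\hat G=G[I\cup J,I\cup J]$. Since $(\hat G+i)^\dagger(\hat G+i)\ge1+\hat G^\dagger\hat G$,

$$|\det G[I,J]|\le\det(1+\hat G^\dagger\hat G)^{1/2}\le|\det(\hat G+i)|\le\sum_S|\det\hat G[S,S]| .$$

This reduces the claim to principal minors.

*Proof of Eq. (14).* The assumptions on $\rho$ give $\mathbb E|V-\zeta|^{-t}\asymp(1+|\zeta|)^{-t}$. Let $\mathcal P$ be affine in each of $V_x,V_y$, and let $[\mathcal P]$ be its largest coefficient in modulus. Applying the bound twice gives $\mathbb E|\mathcal P|^{-t}\le C[\mathcal P]^{-t}$.

All positive moments of $\mathcal P/[\mathcal P]$ are bounded. Hölder's inequality then gives $\mathbb E|\mathcal P_1/\mathcal P_2|^t\le C([\mathcal P_1]/[\mathcal P_2])^t$. The reverse bound follows by applying this to the reciprocal and using Cauchy–Schwarz.

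*Proof of Eq. (17).* Let $M$ be the set of marked sites and $\gamma'=\gamma\setminus M$. We have $\det G[\gamma,\gamma]=\det G[M,M]\det G^M[\gamma',\gamma']$. By Eq. (13), we may delete $M$ at a cost $C^k$.

As a function of one energy on $\gamma'$, the weight has the form $c/(V-\zeta)$. For $\nu=(1-t)/2$ we have

$$|x|^{-t}-|x-i\eta|^{-t}\le\eta^\nu|x|^{-t-\nu}.$$

Subtracting $i\eta$ from this energy therefore multiplies the $t$-th moment by at least $1-C\eta^\nu$. Choose $\eta^\nu=c/n$ with $c$ small, and do this at every site of $\gamma'$. The total cost is at most a factor 2. From now on $H$ and $G$ include these imaginary parts.

Attach independent stationary variables $\tilde\Gamma$ at depth $R+1$. Run Eq. (3) up each side tree, using the actual disorder. Let $f_j$ equal one at the path site $j$ and $\prod(-\tilde\Gamma)$ on its side tree down to depth $R$, and let it vanish elsewhere. Then

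$$(H-E)f_j=\sum_{i\in\gamma'}J_{ij}\delta_i+\mathcal R_j ,$$

where $J$ is the tridiagonal tree matrix minus $i\eta$. At a site $y$ of depth $R$, the residual $\mathcal R_j$ equals $f_j(y)\tilde\Sigma_y$, with $\tilde\Sigma_y=\sum_c\tilde\Gamma_c$. At the children of $y$ it equals $f_j(y)$. It vanishes elsewhere.

Apply $G$ and restrict to $\gamma'$. This gives $G[\gamma',\gamma']J=1-G[\gamma',\cdot]\mathcal R$. Expanding the determinant,

$$\det G[\gamma',\gamma']=\frac1{\det J}\sum_{S\subset\gamma'}(-1)^{|S|}\sum_{(x_j)_{j\in S}}\det G[S,(x_j)]\prod_{j\in S}\mathcal R_j(x_j).$$

Since $\|J^{-1}\|_{\rm op}\le1/\eta$, we have $|\det J|^{-1}\le\eta^{-|S|}|\det J_{\gamma'\setminus S}|^{-1}$. The right side does not depend on the sites of $S$ or their side trees. Removing $i\eta$ from this last determinant only increases the bound.

We bound the $t$-th moment of each term in three steps.

1. Let $y$ be the depth-$R$ site equal to $x_j$ or to its parent. Then $|f_j(y)|=|w_y|/|\zeta-\tilde\Sigma_y|$. Here $w_y$ is the tree weight of the $R-1$ sites strictly between $j$ and $y$, and $\zeta$ does not depend on $\tilde\Sigma_y$. Every site has a child joined by a present bond, so the density bound of Appendix A applies to $\tilde\Sigma_y$. Averaging over it bounds $|\mathcal R_j(x_j)|^t$ by $C|w_y|^t$.

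2. Only the minor of $G$ now depends on the energies in $S$ and at the $x_j$. By Eq. (13), it contributes $C^{|S|}$.

3. The remaining factors are independent. For each $j\in S$, the sum over $x_j$ gives at most $CZ_{R-1}(t)\le C\lambda(t)^R$. After summing over itineraries, the segments of $\gamma'\setminus S$ give at most $C^{k+|S|}\lambda(t)^n$.

Summing over $S$ yields $C^k\lambda(t)^n[1+C\eta^{-t}\lambda(t)^R]^n$. Since $1/\eta$ is a power of $n$, this is Eq. (17).
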